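\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\X{\mathbf X}
\def\HH{\mathcal H}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\e{\mathfrak e}
\def\gap{\operatorname{gap}}
\def\Hull{\operatorname{Hull}}
\def\FC{\operatorname{FC}}
\def\sN{{}^*\N}
\def\sZ{{}^*\Z}
\def\sR{{}^*\R}

\begin{document}

\title{A uniform Tits alternative for coarse median groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that coarse median groups satisfy the Tits alternative, and that they do so uniformly. If a group acts uniformly properly on a geodesic coarse median space of finite rank, coarsely preserving the median, then there is an $N$ such that every finite subset either generates a virtually abelian group or admits two words of length at most $N$ which freely generate a free group. The constant depends only on the parameters of the action. The proof uses the $4$-point condition of Niblo, Wright and Zhang to replace a sequence of actions by a single action on an exact median algebra. Its main step is an analogue of H\"older's theorem for the stabiliser of an end of that algebra.
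\end{abstract}
\maketitle

\section{Introduction}

Bowditch's coarse median spaces \cite{B13} isolate the geometry shared by hyperbolic spaces, CAT(0) cube complexes and mapping class groups. Following \cite{F24}, by a \emph{coarse median group} we mean a finitely generated group whose Cayley graph carries a coarse median of finite rank which is invariant under the group up to a uniform error. Examples include hierarchically hyperbolic groups \cite{BHS} and groups acting geometrically on CAT(0) cube complexes or on connected median spaces of finite rank. Coarse median groups have at most quadratic Dehn function \cite{B13} and the rapid decay property \cite{B14}, but much less is known about their subgroups.

The basic question is whether the Tits alternative holds: must a subgroup which is not virtually abelian contain a non-abelian free group? It was answered positively by Sageev and Wise for cubical groups \cite{SW}, and by Durham, Hagen and Sisto for hierarchically hyperbolic groups \cite{DHS}. Fioravanti proved a version for median spaces of finite rank \cite{F18}. These proofs use hyperplanes, a hierarchy, or a metric which is additive along intervals, and the definition of a coarse median provides none of these.

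The \emph{uniform} alternative asks in addition that the free generators have bounded length with respect to any generating set of the subgroup. Results of this kind are known for linear groups \cite{BG}, hyperbolic groups \cite{K} and mapping class groups \cite{M}. Short free \emph{semigroups} have been found for actions on square complexes and on cube complexes with isolated flats \cite{KS,GJN}, and Wan and Yang obtained uniform growth for certain actions on products of hyperbolic spaces \cite{WY}. The closest result to ours is due to Abbott, Ng and Spriano \cite{ANS}. They find short free subgroups for generating sets of a hierarchically hyperbolic group, provided that it is virtually torsion-free, is not quasi-isometric to any product $\Z\times E$, and either is hierarchically acylindrical or has a non-elementary top-level hyperbolic space.

In this paper we prove the uniform alternative for all coarse median groups (Theorem \ref{main}). Cocompactness is not needed. It is enough that a group acts uniformly properly on a geodesic coarse median space of finite rank, coarsely preserving the median. There is then a constant $N$, depending only on the parameters of the action, such that \emph{for every finite symmetric set $S$ containing the identity, either $\langle S\rangle$ is virtually abelian or $S^N$ contains two free generators of a free group}. In particular all the extra hypotheses in \cite{ANS} can be removed, and the conclusion extends to subgroups. Our proof is by compactness and gives no explicit value for $N$.

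We start from the idea of Niblo, Wright and Zhang \cite{NWZ} that a coarse median is governed by finitely many identities holding up to bounded error, and its rank by the absence of large coarse cubes. Consequently an ultraproduct of coarse median spaces, taken modulo bounded distance, is an exact median algebra of finite rank. Unlike an asymptotic cone, this algebra retains every unbounded scale at once. We show that ping-pong on its halfspaces gives free subgroups of the original groups, and that without ping-pong a group virtually fixes certain ends. The difficulty is that commutators might still translate towards such an end, by amounts which are unbounded but negligible compared with the translations of the generators. We exclude this by ordering the stabiliser of the end and running H\"older's argument with non-standard powers.

Several ingredients have earlier counterparts. Ping-pong on facing halfspaces goes back to Caprace and Sageev \cite{CS}, and Ramsey's theorem is used for a similar purpose by Jankiewicz \cite{J}. Lemma \ref{majority} is a relative of Fioravanti's convex cores \cite{Fcore}. Lemma \ref{flux} adapts the transfer characters of Caprace \cite[Appendix]{CFI} and Fioravanti \cite{F18}. The study of uniform growth through joint displacement is developed by Breuillard and Fujiwara \cite{BF}.

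In Section \ref{prelim} we recall the definitions and construct the exact median algebra. In Section \ref{skew} we approximate its skewered halfspaces by subsets of the original spaces. Section \ref{noping} studies groups without ping-pong, and Section \ref{holder} contains the H\"older theorem. We deduce the alternative in Section \ref{tits}, and in Section \ref{example} we observe that it fails for actions which are only proper.

\section{Preliminaries}\label{prelim}

Finite generating sets are taken to be symmetric and to contain $1$. We will often use the fact that if $\langle S\rangle$ acts transitively on a set with at least $n$ elements, then $|S^nc|\geqslant n$ for each point $c$.

\subsection{Median algebras and halfspaces}
A \emph{median algebra} is a set $M$ with a symmetric ternary operator $\mu$ satisfying $\mu(a,a,b)=a$ and the $4$-point condition
\[
\mu(\mu(a,b,c),b,d)=\mu(a,b,\mu(c,b,d)).
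\]
The \emph{interval} $[a,b]$ is $\{\mu(a,b,z):z\in M\}$, and a set is \emph{convex} if it contains the interval between any two of its points. A \emph{halfspace} is a set $h$ such that $h$ and its complement $h^*$ are non-empty and convex. Halfspaces $h,k$ are \emph{nested} if one contains the other, and \emph{transverse} if each of $h,h^*$ meets each of $k,k^*$. An automorphism $t$ \emph{skewers} $h$ if $th\subsetneq h$.

We need the following standard facts, see \cite{R,B13}. Disjoint non-empty convex sets are separated by a halfspace. Finitely many pairwise intersecting convex sets have a common point (the Helly property). The convex hull of a convex set $C$ and a point $x$ is $\bigcup_{y\in C}[y,x]$. The \emph{rank} of $M$ is the largest number of pairwise transverse halfspaces, and it does not increase on passing to subalgebras or homomorphic images. Finite sets generate finite subalgebras, and these are vertex sets of CAT(0) cube complexes.

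We topologise the set of halfspaces as a subset of $\{0,1\}^M$. The set $\HH(x|y)$ of halfspaces containing $y$ but not $x$ is compact and open. If $a,b$ are adjacent in a finite subalgebra $\Pi$, then $\HH(a|b)$ consists of all halfspaces having a given intersection with $\Pi$. Hence every compact open set is a disjoint union of finitely many such sets, for any sufficiently large $\Pi$.

\subsection{Coarse median spaces and actions}
\begin{defn}[Bowditch, \cite{B13}]
A ternary operator $\mu$ on a metric space $(X,d)$ is a \emph{coarse median of rank at most $r$} if there are an affine function $\rho$ and a function $H\colon\N\to[0,\infty)$ such that:
\begin{itemize}
\item[(C1)] $d(\mu(a,b,c),\mu(a',b',c'))\leqslant\rho(d(a,a')+d(b,b')+d(c,c'))$ for all points of $X$;
\item[(C2)] for each $A\subseteq X$ with $1\leqslant|A|\leqslant p$ there are a finite median algebra $\Pi$ of rank at most $r$ and maps $\pi\colon A\to\Pi$, $\lambda\colon\Pi\to X$, such that $\lambda$ preserves medians up to distance $H(p)$ and $\lambda\pi$ moves points at most $H(p)$.
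\end{itemize}
\end{defn}

As in \cite{NWZ} we write $[a,b]=\{\mu(a,b,z):z\in X\}$.

\begin{defn}
An \emph{action with parameters $P=(\rho,H,r,\kappa)$} is an isometric action of a group $G$ on a geodesic space $X$ with a coarse median as above, such that
\[
d(g\mu(x,y,z),\mu(gx,gy,gz))\leqslant\kappa
\]
for all $g\in G$ and $x,y,z\in X$. For a non-decreasing function $f\colon[0,\infty)\to\N$, the action is \emph{$f$-proper} if $|\{g\in G:d(x,gx)\leqslant R\}|\leqslant f(R)$ for all $x$ and $R$. It is \emph{uniformly proper} if it is $f$-proper for some $f$.
\end{defn}

The action of a coarse median group on its Cayley graph is of this kind. We write $\tau(g)=\lim_n d(x,g^nx)/n$ for the stable translation length.

\subsection{The exact median algebra}\label{ultra}
Let $G_i\curvearrowright X_i$, $i\in\N$, be actions with the same parameters $P$, not necessarily proper. Fix a non-principal ultrafilter on $\N$, to which ``almost all'' will refer. Let $\X$ and $\Gamma$ be the set-theoretic ultraproducts of the $X_i$ and of the $G_i$, and let $\sN,\sZ,\sR$ be the ultrapowers of $\N,\Z,\R$. An element of $\sR$ is \emph{finite} if its absolute value is bounded by a real number, and \emph{infinite} otherwise. Distances, medians, translation lengths and powers $g^n$ with $n\in\sZ$ are defined coordinatewise. Integers are ordinary ones unless stated otherwise. In particular ``a power of $g$'' means $g^m$ with $1\leqslant m\in\N$, and the subgroup generated by a subset of $\Gamma$ has its usual meaning.

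A set is \emph{internal} if it is an ultraproduct of subsets. Induction over $\sN$ is valid for statements which define internal sets. An internal set covered by countably many internal sets is covered by finitely many of them (\emph{saturation}).

Let $M$ be the quotient of $\X$ in which points at finite distance are identified. We identify subsets of $M$ with their preimages in $\X$, which are usually not internal.

\begin{lem}
$M$ is a median algebra of rank at most $r$, on which $\Gamma$ acts by automorphisms.
\end{lem}

\begin{proof}
The operator descends to $M$ by (C1), and $\Gamma$ preserves it since $\kappa$ is fixed. The three median axioms hold in $X_i$ up to errors depending only on $P$, by the $4$-point characterisation \cite[Theorem 3.1]{NWZ} and the estimates preceding it. So they hold exactly in $M$.

Given $p$ points of $M$, lift them to $\X$ and apply (C2) in each coordinate, with $\Pi$ generated by $p$ points. There are finitely many such algebras, so the same $\Pi$ occurs for almost all $i$. We obtain a homomorphism $\Pi\to M$ whose image contains the given points. This bounds the rank.
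\end{proof}

For non-empty proper internal sets $A\supseteq B$ in $\X$, put
\[
\gap(A,B)=d(\X\setminus A,B)\in\sR.
\]
This is $\Gamma$-invariant, and it is infinite if there is a halfspace $k$ with $A\supseteq k\supseteq B$. Since the spaces $X_i$ are geodesic, for $A\supseteq B\supseteq C$ we have
\begin{equation}\label{super}
\gap(A,C)\geqslant\gap(A,B)+\gap(B,C).
\end{equation}
Suppose that $gB\subseteq B$ and $\gap(B,gB)\geqslant1$. Then $\gap(B,g^nB)\geqslant n\gap(B,gB)$ for all $n\in\sN$, and therefore
\begin{equation}\label{escape}
\tau(g)\geqslant\gap(B,gB),\qquad\bigcap_{n\in\sZ}g^nB=\emptyset,\qquad\bigcup_{n\in\sZ}g^nB=\X.
\end{equation}

\subsection{Measuring halfspaces at a given scale}\label{scale}
Let $T\in\sR$ be positive and infinite. Define $d_T(x,y)\in[0,\infty]$ to be the ultralimit of $d(x,y)/T$. The points at finite $d_T$-distance from a point $o$, modulo distance zero, form the \emph{cone} $Z_T(o)$. It is a complete geodesic space with a Lipschitz median of rank at most $r$. We use two results about such spaces.
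\begin{itemize}
\item A geodesic metric on a median algebra of finite rank, for which the median is Lipschitz, is bi-Lipschitz equivalent to a median metric inducing the same median \cite{Z}, \cite[Section 6]{B18}.
\item A complete connected median metric space of finite rank has a canonical bi-Lipschitz equivalent CAT(0) metric \cite{B16}. Hence any group of its isometries with a bounded orbit fixes a point.
\end{itemize}
For a compact open set $E$ of halfspaces of $M$, define
\[
\nu_T(E)=\sup\sum_jd_T(x_j,y_j)\in[0,\infty],
\]
where the supremum is over finite families with the sets $\HH(x_j|y_j)$ disjoint and contained in $E$.

\begin{lem}\label{measure}
The function $\nu_T$ is $\Gamma$-invariant and finitely additive. On each cone, $\ell_T(x,y)=\nu_T(\HH(x|y))$ is a median metric bi-Lipschitz equivalent to $d_T$.
\end{lem}

\begin{proof}
Invariance under $\Gamma$ and under $h\mapsto h^*$ is clear, as is superadditivity. Suppose that $\HH(x|y)\subseteq E_1\sqcup E_2$. A geodesic edge path from $x$ to $y$ in a large finite subalgebra partitions $\HH(x|y)$ into sets $\HH(z_{j-1}|z_j)$, each lying in $E_1$ or in $E_2$. The triangle inequality now gives subadditivity.

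Clearly $\ell_T\geqslant d_T$. For the converse, let $\lambda$ be a median metric on the cone of $x$ and $y$ which is bi-Lipschitz equivalent to $d_T$. Let $\HH(x_j|y_j)$ be disjoint subsets of $\HH(x|y)$, and put $x_j'=\mu(x,y,x_j)$ and $y_j'=\mu(x,y,y_j)$. These points lie in the same cone, and $\HH(x_j'|y_j')=\HH(x_j|y_j)$. Hence $x_j=\mu(x_j,y_j,x_j')$ and $y_j=\mu(x_j,y_j,y_j')$. By (C1) we get $d_T(x_j,y_j)\leqslant c\lambda(x_j',y_j')$, with $c$ depending only on $\rho$ and $\lambda$. On a finite subalgebra, $\lambda$ is a sum of non-negative weights over separating hyperplanes, so $\sum_j\lambda(x_j',y_j')\leqslant\lambda(x,y)$. Thus $\ell_T\leqslant c\lambda$.

Finally, additivity gives $\ell_T(x,y)+\ell_T(y,z)=\ell_T(x,z)+2\ell_T(y,\mu(x,y,z))$, so $\ell_T$ is a median metric inducing $\mu$.
\end{proof}

\section{Skewered halfspaces can be approximated internally}\label{skew}

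An arbitrary halfspace of $M$ says little about the spaces $X_i$. A skewered one, however, can be replaced by an internal set. Suppose that $t\in\Gamma$ skewers $h$. We define the \emph{end} and the \emph{strip} of the pair to be the following sets of halfspaces:
\begin{align*}
\e(t,h)&=\{k:k\supseteq t^nh\text{ for some }n\in\N\},\\
\U(t,h)&=\{k:t^{-n}h\supseteq k\supseteq t^nh\text{ for some }n\in\N\}.
\end{align*}
Neither changes when $t$ is replaced by a power. Any two members of the strip are nested or transverse, so among any $r+1$ of them two are nested.

\begin{prop}\label{strip}
After replacing $t$ by a power, the following hold.
\begin{enumerate}
\item $\U(t,h)=\bigsqcup_{j\in\Z}t^jF$ for a compact open set $F$.
\item $t^2h\subseteq k\subseteq h$ for all $k\in F$.
\item There is an internal set $A$ with $th\subseteq A\subseteq h$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\in\U=\U(t,h)$. Two of $k,tk,\ldots,t^rk$ are nested and all large powers of $t$ skewer $k$, so $t^{r!}$ skewers $k$. We may therefore assume that $t$ skewers every member of $\U$. Choose $x\in t^{-1}h\setminus h$ and consider the compact open set
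\[
E=\{k:\ t^jx\in k\text{ for }1\leqslant j\leqslant r+1,\ \ t^jx\notin k\text{ for }-r\leqslant j\leqslant0\}.
\]
It contains $h$, and it contains exactly one $\langle t\rangle$-translate of each member of $\U$.

Let $k\in E$. The halfspaces $k,tk,\ldots,t^rk$ contain $t^{r+1}x$ and miss $x$, so $t^ak$ and $t^bk$ are nested for some $0\leqslant a<b\leqslant r$. As $t^{a+1}x\in t^ak\setminus t^bk$, the element $t^{b-a}$ skewers $k$. It follows that $\sigma=t^{r!}$ skewers $k$, and that $t^jx\in k$ exactly when $j\geqslant1$. In particular, any two $\langle\sigma\rangle$-translates of members of $E$ are nested or transverse.

For $k,k'\in E$ define
\[
\alpha(k,k')=\inf\{n\in\Z:\sigma^nk'\subseteq k\}\in\{0,1,\ldots,\infty\}.
\]
This satisfies the triangle inequality, so $\delta(k,k')=\alpha(k,k')+\alpha(k',k)$ is an extended pseudo-metric. Suppose that $k_0,\ldots,k_r\in E$ have pairwise $\delta$-distances at least $r+1$. The inequalities
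\[
n_q-n_p\leqslant\alpha(k_p,k_q)-1\qquad(p\neq q)
\]
have an integer solution, because the right hand sides have non-negative sum around every simple cycle. The halfspaces $\sigma^{n_p}k_p$ are then pairwise non-nested, hence pairwise transverse, which is impossible.

So $E$ is covered by at most $r$ balls of $\delta$-radius $r$. Therefore the relation $\delta<\infty$ has finitely many classes, each of finite diameter. The class of $k$ thus has the form $\{k'\in E:\sigma^nk\subseteq k'\subseteq\sigma^{-n}k\}$ for some $n$. This set is closed, and since there are finitely many classes it is also open. The class of $h$ is $E\cap\U$. Translating it, we obtain a compact open fundamental domain $F_0$ for $\langle t\rangle$ on $\U$, and an integer $m\geqslant1$, with $t^mh\subseteq k\subseteq h$ for all $k\in F_0$.

Choose $a,b\in\X$ at infinite distance with $\HH(a|b)\subseteq F_0$, and put
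\[
A=\{z\in\X:\ d(\mu(a,b,z),b)<d(\mu(a,b,z),a)\}.
\]
If $z\in A$ then $\mu(a,b,z)\neq a$ in $M$, so some member of $\HH(a|b)$ contains $z$. If $z\notin A$ then $\mu(a,b,z)\neq b$ in $M$, so some member of $\HH(a|b)$ misses $z$. Hence $t^mh\subseteq A\subseteq h$. Now take $F=\bigcup_{0\leqslant j<m}t^jF_0$ and replace $t$ by $t^m$.
\end{proof}

\begin{cor}\label{locate}
If $t$ skewers a halfspace then $\tau(t)$ is infinite. Moreover, for each $p\in M$, some power of $t$ skewers a halfspace separating two points of $\langle t\rangle p$.
\end{cor}

\begin{proof}
Take a power $g$ of $t$, a halfspace $h$ and an internal set $A$ with $gh\subseteq A\subseteq h$. Since $gA\subseteq gh\subseteq A$, the number $\gap(A,gA)$ is infinite and (\ref{escape}) applies. In particular a lift of $p$ lies in $g^nA\setminus g^{n+1}A$ for some $n\in\sZ$. Then $g^nh$ contains $p$ but not $g^{-2}p$.
\end{proof}

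We say that a subgroup $K\leqslant\Gamma$ \emph{has ping-pong} if there are pairwise disjoint halfspaces $h_1,h_2,h_3,h_4$ and elements $g,g'\in K$ with $gh_1^*\subseteq h_2$ and $g'h_3^*\subseteq h_4$. Note that $g$ then skewers $h_1^*$.

\begin{cor}\label{free}
If $K$ has ping-pong, then it contains elements $(a_i),(b_i)$ such that $a_i,b_i$ freely generate a free subgroup of $G_i$ for almost all $i$.
\end{cor}

\begin{proof}
Choose $m$ and an internal set $A$ with $g^mh_1^*\subseteq A\subseteq h_1^*$. The non-empty internal sets $A_1=\X\setminus g^{-m}A$ and $A_2=gA$ lie in $h_1$ and $h_2$ respectively, and $g^{m+1}(\X\setminus A_1)=A_2$. In the same way we find $A_3\subseteq h_3$ and $A_4\subseteq h_4$ for a power of $g'$. These equations and the disjointness of the four sets hold in almost all coordinates, where the classical ping-pong lemma applies.
\end{proof}

\section{Groups without ping-pong}\label{noping}

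We next construct base points and virtually invariant ends for a subgroup $K\leqslant\Gamma$. Translates are taken under $K$. Call a halfspace \emph{narrow} if no three of its translates are pairwise disjoint, and let $w$ be the Ramsey number $R(3,r+1)$.

\begin{lem}\label{narrow}
\begin{enumerate}
\item If $K$ has no ping-pong, then for each halfspace $h$ one of $h,h^*$ is narrow.
\item If $h$ is narrow, then among any $w$ translates of $h$ which miss a common point, two are nested.
\item If $h$ is narrow, then the relation ``$k\cap k'$ contains a translate of $h$'' is an equivalence relation on $Kh$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise there are disjoint translates $g_1h,g_2h\subseteq h^*$ and disjoint translates $g_3h^*,g_4h^*\subseteq h$. The elements $g_1g_3^{-1}$ and $g_2g_4^{-1}$ play ping-pong on these four halfspaces.

(2) Two halfspaces missing a common point are nested, disjoint or transverse. Apply Ramsey's theorem.

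(3) Suppose that the intersection of two translates lying in $h$ contains no translate. Then every translate contains such a pair. Iterating gives $2^n$ pairwise non-nested translates in $h$ for every $n$, contrary to (2). So any two translates contained in a third are related, and transitivity follows.
\end{proof}

We call the equivalence classes in (3) the \emph{classes of $h$}. They are permuted transitively by $K$, and the intersection of finitely many members of a class contains another member. By (2), fewer than $w$ classes have a member which misses a given point.

\begin{lem}\label{majority}
Let $K$ be finitely generated and $o\in M$. There is a point $p$ in the subalgebra generated by $Ko$ such that every narrow halfspace with at least $4w$ classes contains $Kp$.
\end{lem}

\begin{proof}
Let $S$ be a finite generating set, and let $\gamma$ be the position at time $n$ of the lazy simple random walk on $K$. Consider a transitive $K$-set $C$ with at least $4w$ elements, and let $\theta$ be the distribution of $\gamma^{-1}c$ for some $c\in C$. The Markov operator $Q$ on $\ell^2(C)$ satisfies $0\leqslant Q\leqslant1$, and $\theta=Q^n\delta_c$. Hence
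\[
\sum_{s\in S}\|s\theta-\theta\|^2=4|S|\langle(1-Q)Q^{2n}\delta_c,\delta_c\rangle\leqslant2|S|/n.
\]
Every point of $C$ is within $4w$ steps of at least $4w$ points, so
\[
\max\theta\leqslant\frac1{4w}+4w\sqrt{2|S|/n}.
\]
Fix $n$, independently of $C$ and $c$, so that this is at most $1/(2w)$.

Let $\Pi$ be the finite subalgebra generated by $S^no$. The convex subsets of $\Pi$ which contain $\gamma o$ with probability greater than $1/2$ intersect pairwise, so they have a common point $p$. Now let $h$ be narrow with at least $4w$ classes. If $\gamma o\notin h$ then $\gamma^{-1}h$ lies in one of the fewer than $w$ classes having a member which misses $o$. This has probability less than $1/2$, so $p\in h$. The same applies to each translate of $h$.
\end{proof}

\begin{lem}\label{end}
Let $K$ be finitely generated. Let $h$ be a narrow halfspace with $c<\infty$ classes which is skewered by an element of $K$. Then some $s\in K$ skewers $h$ and is such that the stabiliser of $\e(s,h)$ in $K$ has index less than $cw$.
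\end{lem}

\begin{proof}
The stabiliser $K_1$ of the class containing $h$ has index $c$. Let $S$ be a finite generating set for $K_1$, and choose $s\in K$ with $sh\subsetneq\gamma h$ for all $\gamma\in S^{2w}$.

\emph{Claim:} For each $\gamma\in S^{2w}$ and $n\in\N$, we have $\gamma s^nh\not\subseteq s^{n'}h$ for all large $n'\in\N$.

\emph{Proof of Claim:} Otherwise the inclusion holds for all $n'$. Take $m$ and an internal set $A$ with $s^mh\subseteq A\subseteq h$. Then $\gamma s^{-m}A\supseteq\gamma h\supseteq sA$, and $\gamma s^nA\subseteq s^{n'}A$ for all $n'$. Taking $n'=n+2m+1$ gives
\[
\gap(A,s^{n+m}A)=\gap(\gamma s^{-m}A,\gamma s^nA)\geqslant\gap(A,s^{n+2m}A).
\]
This contradicts (\ref{super}), since $\gap(A,s^mA)$ is infinite. The claim follows.

Put $\e=\e(s,h)$ and suppose that $|K_1\e|\geqslant w$. Then there are $\gamma_1,\ldots,\gamma_w\in S^w$ with the ends $\gamma_p\e$ distinct. Number them so that $\gamma_p\e\not\subseteq\gamma_q\e$ for $p<q$. Choose positive integers $n_1,\ldots,n_w$ in turn, each sufficiently large, and set $k_p=\gamma_ps^{n_p}h$. For $p<q$, the choice of $n_p$ ensures that $k_p\notin\gamma_q\e$, so $k_q\not\subseteq k_p$. By the claim, the choice of $n_q$ ensures that $k_p\not\subseteq k_q$. All the $k_p$ lie in $h$, since $sh\subseteq\gamma_p^{-1}h$. This contradicts Lemma \ref{narrow}(2).
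\end{proof}

Call a subset of $\Gamma$ \emph{hyperfinite} if it is an ultraproduct of finite sets. A hyperfinite set $S$ has \emph{finite displacement} if $\max_{s\in S}d(x,sx)$ is finite for some $x\in\X$.

\begin{lem}\label{fixed}
Let $S$ be hyperfinite. Suppose that $\langle S\rangle=KS$, where $K$ is a finitely generated subgroup no element of which skewers a halfspace. Then $S$ has finite displacement.
\end{lem}

\begin{proof}
Suppose that $T=\inf_x\max_{s\in S}d(x,sx)$ is infinite, and choose $o$ at which the maximum is at most $2T$. Then $\langle S\rangle$ acts on the cone $Z_T(o)$. Let $p$ be given by Lemma \ref{majority} for $K$ and $o$. It defines a point of this cone.

The group $K$ has no ping-pong, and all classes of narrow halfspaces are singletons. So each halfspace separating two points of $Kp$ has fewer than $4w$ translates. The intersection of the subgroups of index less than $4w$ in $K$ preserves all these halfspaces, and therefore fixes $p$. Thus $Kp$ is finite, and $\langle S\rangle o=KSo$ is bounded in the cone.

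By Section \ref{scale}, $\langle S\rangle$ fixes a point of the cone. Let $x\in\X$ represent it. The maximum of $d(x,sx)$ is attained by an element of $S$, so it is less than $T/2$, a contradiction.
\end{proof}

\section{A H\"older theorem for the stabiliser of an end}\label{holder}

H\"older's theorem says that an archimedean ordered group is abelian. We will prove the following analogue.

\begin{thm}\label{hol}
Let $t\in\Gamma$ skewer $h$, and let $\Sigma$ be the stabiliser of $\e(t,h)$ in $\Gamma$. Then no element of $[\Sigma,\Sigma]$ skewers $h$.
\end{thm}

The statement is false for abstract median algebras, as one sees by letting a bi-ordered free group act on itself. We will use the fact that elements of $\Gamma$ are isometries with non-standard powers.

Until the theorem is proved we fix $t,F,A$ as in Proposition \ref{strip}, and write $\e=\e(t,h)$, $\U=\U(t,h)$ and $A_j=t^jA$. Call $u\in\Sigma$ \emph{positive} if some power of $u$ skewers a member of $\U$, \emph{negative} if $u^{-1}$ is positive, and \emph{null} if it is neither. These properties are unaffected by taking powers.

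\subsection{Propagation along the strip}
By Proposition \ref{strip}(3), every positive element has a power to which the next lemma applies.

\begin{lem}\label{prop}
Let $g\in\Sigma$ and $k\in\U$, and let $B$ be an internal set with $gk\subseteq B\subseteq k$. Then $I=\{n\in\sN:g^nk\in\U\}$ is an initial segment of $\sN$, and:
\begin{enumerate}
\item for each $j\in\N$ there is an $n\in I$ with $g^nk\subseteq A_j$;
\item $g^n\in\Sigma$ for all $n\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
The sets $B_n=g^nB$ decrease with $n\in\sN$, and $g^{n+1}k\subseteq B_n\subseteq g^nk$. So the halfspaces $g^nk$ also decrease, and $n\in I$ if and only if $g^nk\in\e$. Thus $I$ is an initial segment containing $0$. It is closed under $n\mapsto n+1$, because $g\in\Sigma$.

Fix $j\in\N$. We claim that for every $n\in\sN$,
\begin{equation}\label{dich}
B_{n+1}\subseteq A_j\quad\text{or}\quad B_n\supseteq A_{j+2}.
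\end{equation}
This holds for $n\in I$: by Proposition \ref{strip}, the halfspace $g^{n+1}k\in\U$ either lies in $t^{j+1}h\subseteq A_j$ or contains $t^{j+2}h\supseteq A_{j+2}$. Now suppose that (\ref{dich}) holds for some $n$. The first alternative persists for $n+1$, while the second implies $n\in I$ and hence $n+1\in I$. The statement (\ref{dich}) defines an internal set, so the claim follows by induction.

By (\ref{escape}) the second alternative fails for large $n$. Let $n$ be least with $B_{n+1}\subseteq A_j$. Either $n=0$ or the second alternative holds for $n-1$. In both cases $n+2\in I$, and $g^{n+2}k\subseteq A_j$. This proves (1).

Let $n\in I$, and choose $a\in\N$ with $A_{-a}\supseteq B$ and $B_{n+1}\supseteq A_a$. If $2n\notin I$, then (\ref{dich}) gives $B_{2n+1}\subseteq A_{3a+1}$, and so
\[
\gap(A_{-a},A_a)\geqslant\gap(B,B_n)=\gap(B_{n+1},B_{2n+1})\geqslant\gap(A_a,A_{3a+1}).
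\]
The last term equals $\gap(A_{-a},A_{a+1})$, contradicting (\ref{super}). Hence $I$ is closed under addition. By (1), $\e$ is the set of halfspaces containing $g^{n'}k$ for some $n'\in I$, and so $g^n\e=\e$.
\end{proof}

By (1), a positive element has a power which skewers members of $\U$ inside every $t^jh$. A given element of $\Sigma$ carries these into $\U$ once $j$ is large. So positivity is invariant under conjugation in $\Sigma$.

\begin{lem}\label{sign}
Consider the following condition on $u\in\Sigma$.
\begin{itemize}
\item[$(*)$] There are integers $m,j\geqslant1$ and an internal set $B$ with $A_j\subseteq B\neq\X$, $u^mB\subseteq B$ and $\gap(B,u^mB)\geqslant1$.
\end{itemize}
Positive elements satisfy $(*)$ and negative elements do not. In particular, no element is both positive and negative.
\end{lem}

\begin{proof}
The first assertion follows from Proposition \ref{strip}(3). Suppose that $u$ is negative and satisfies $(*)$. By Lemma \ref{prop}(1) and Proposition \ref{strip}(3), there are a power $g$ of $u^{-m}$, a halfspace $k\subseteq A_j$ and an internal set $B'$ with $gk\subseteq B'\subseteq k$. Then $g^nB'\subseteq B'\subseteq B$, so $B'\subseteq g^{-n}B$, for all $n\in\sN$. This contradicts (\ref{escape}).
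\end{proof}

\subsection{Ordering the stabiliser}
To show that products of positive elements are positive, we measure the flow of halfspaces along a strip.

\begin{lem}\label{flux}
There is a homomorphism $\varphi\colon\Sigma\to\R$ such that $\varphi(t)>0$ and every $u$ with $\varphi(u)>0$ is positive.
\end{lem}

\begin{proof}
Write $F$ as a finite disjoint union of non-empty sets $\HH(a|b)$, and let $T$ be the largest of the distances $d(a,b)$, for some choice of lifts to $\X$. By Lemma \ref{measure} we have $0<\nu_T(F)<\infty$. Put $\V_j=\bigcup_{n\geqslant j}t^nF$.

For $u\in\Sigma$ and any $j$, both $u\V_j$ and $u^{-1}\V_j$ contain $\V_{j'}$ for large $j'$. So there are $a,b,c\in\N$ with $u\V_0\supseteq\V_a\supseteq u\V_b\supseteq\V_c$, and
\[
u\V_0\setminus\V_a=u(\V_0\setminus\V_b)\setminus(\V_a\setminus\V_c)
\]
is a compact open set of finite measure. We may therefore define
\[
\varphi(u)=\nu_T(\V\setminus u\V)-\nu_T(u\V\setminus\V),
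\]
where $\V$ is any disjoint union of some $\V_j$ with a compact open set of finite measure. By additivity and invariance, $\varphi$ is independent of $\V$ and is a homomorphism. Clearly $\varphi(t)=\nu_T(F)$.

Suppose that $u$ is not positive, and let $v=u^{-r!}$. Choose $j\geqslant0$ so that $u,u^2,\ldots,u^r$ and $v$ all map $\V_j$ into $\V_0$. If $k\in\V_j$, then $k$ and $u^mk$ are nested for some $1\leqslant m\leqslant r$. As $u^m$ does not skewer $k$, we get $u^mk\supseteq k$ and hence $vk\subseteq k$. Pick $z\in t^{j+2}h\setminus t^{j+3}h$ and take $\V=\{k\in\V_0:z\notin k\}$. Then $\V_{j+3}\subseteq\V\subseteq\V_j$ and $v\V\subseteq\V$. Therefore $\varphi(v)\geqslant0$, that is, $\varphi(u)\leqslant0$.
\end{proof}

The homomorphism $\varphi$ vanishes on elements which are negligible at scale $T$. To detect those we apply the lemma to a smaller strip.

\begin{lem}\label{conrad}
Let $K\leqslant\Sigma$ be a finitely generated subgroup containing a positive element. There is a non-zero homomorphism $\psi\colon K\to\R$ such that every $u$ with $\psi(u)>0$ is positive.
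\end{lem}

\begin{proof}
Let $S$ be a finite generating set. By Lemma \ref{prop}(1) there is a $k\in\U$, skewered by an element of $K$, with $\gamma k\subseteq h$ for all $\gamma\in S^w$. The $K$-translates of $k$ lie in $\e$, so they intersect pairwise and $k$ is narrow. By Lemma \ref{narrow}(2) the set $S^wk$ meets fewer than $w$ classes, so $k$ has fewer than $w$ classes altogether. Lemma \ref{end} gives an $s\in K$ skewering $k$, and a normal subgroup $K_0\leqslant K$ of finite index $m$ which fixes $\e(s,k)$.

Let $\varphi'$ be the homomorphism given by Lemma \ref{flux} for this end, so that $\varphi'(s)>0$. If $u\in K_0$ and $\varphi'(u)>0$, then by Lemmas \ref{flux} and \ref{prop}(1) a power of $u$ skewers a halfspace lying between $k$ and some $s^nk$. Such a halfspace belongs to $\U$, because $s\in\Sigma$. Hence $u$ is positive in our original sense.

Let $\varphi''(u)=\sum_\gamma\varphi'(\gamma u\gamma^{-1})$, where $\gamma$ runs over a transversal for $K_0$ containing $1$. This homomorphism on $K_0$ is invariant under conjugation by $K$. So $K_0/\ker\varphi''$ is central of index $m$ in $K/\ker\varphi''$, and the transfer shows that $\psi(u)=\varphi''(u^m)$ is a homomorphism on $K$. If $\psi(u)>0$, then a conjugate of $u^m$ is positive, and so is $u$. Finally, no conjugate of $s^m$ is negative, so $\psi(s)\geqslant\varphi'(s^m)>0$.
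\end{proof}

\subsection{Proof of Theorem \ref{hol}}
Let $u,v\in\Sigma$ be positive or null. If $\langle u,v\rangle$ contains a positive element, take $\psi$ from Lemma \ref{conrad}. Then $\psi(u),\psi(v)$ are non-negative and not both zero, so $uv$ and at least one of $u,v$ are positive. Otherwise every element of $\langle u,v\rangle$ is null. It follows that the null elements form a normal subgroup $\Sigma_0$, and that the positive elements define a bi-invariant total order on $\Sigma/\Sigma_0$. We compare elements of $\Sigma$ using this order. Since $h\in\U$, it suffices to show that $\Sigma/\Sigma_0$ is abelian.

\emph{Claim:} For each positive $u$ and each $\gamma\in\Sigma$, there is an $n\in\sZ$ with $u^n\in\Sigma$ and $u^n\leqslant\gamma<u^{n+1}$.

\emph{Proof of Claim:} It suffices to prove this for a power $g$ of $u$, since consecutive powers of $g$ are finitely many steps of $u$ apart. Take $g,k,I$ as in Lemma \ref{prop}. As $\gamma^{\pm1}k\in\e$, there is an $n_0\in I$ with $g^{n_0}k$ strictly contained in both $\gamma k$ and $\gamma^{-1}k$. So $g^{-n_0}<\gamma<g^{n_0}$. For $n$ in the internal set $J=\{n\in\sZ:|n|\leqslant n_0\}$, the element $\gamma_n=g^{-n}\gamma$ lies in $\Sigma$.

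If some $\gamma_n$ is null we are done. Otherwise, by Lemma \ref{sign}, $J$ is partitioned into the set $J^+$ where $\gamma_n$ satisfies $(*)$ and the set $J^-$ where $\gamma_n^{-1}$ does. Each is a countable union of internal sets, indexed by the integers $m,j$ in $(*)$. By saturation $J^+$ is internal. It contains $-n_0$ but not $n_0$, and its largest element $n$ satisfies $g^n<\gamma<g^{n+1}$. This proves the claim.

Suppose that $c=(\gamma\gamma')(\gamma'\gamma)^{-1}$ is positive for some $\gamma,\gamma'\in\Sigma$. Given a positive $u$, take $n,n'$ as in the claim for $\gamma,\gamma'$. Then $\gamma\gamma'<u^{n+n'+2}$ and $\gamma'\gamma\geqslant u^{n+n'}$, so $c<u^2$. If $1<u<c$, then applying this to $u^{-1}c$ gives $c<u^{-1}cu^{-1}c$, that is, $u^2<c$, a contradiction. So $c$ is the least positive element of $\Sigma/\Sigma_0$. By the claim, $\gamma$ and $\gamma'$ then agree modulo $\Sigma_0$ with elements $c^n,c^{n'}\in\Sigma$, where $n,n'\in\sZ$. These commute, so $c$ is null. This contradiction completes the proof. \qed

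\subsection{Commutators have finite displacement}
We can now describe groups without ping-pong. No properness assumption is involved.

\begin{thm}\label{structure}
Let $L\leqslant\Gamma$ be finitely generated without ping-pong, and let $L_0$ be the intersection of its subgroups of index at most $4w^2$. Then $L_0$ has finite index, and every finite subset of $[L_0,L_0]$ has finite displacement.
\end{thm}

\begin{proof}
The index is finite because $L$ is finitely generated. By Lemma \ref{fixed} it suffices to show that no $g\in[L_0,L_0]$ skewers a halfspace. Suppose that some $g$ does, and let $p$ be given by Lemma \ref{majority} for $L$. By Corollary \ref{locate} we may assume that $g$ skewers a halfspace $h$ separating two points of $Lp$. Replacing $(g,h)$ by $(g^{-1},h^*)$ if necessary, we may assume that $h$ is narrow. It then has fewer than $4w$ classes. By Lemma \ref{end}, there is an $s$ skewering $h$ such that $L_0$ fixes $\e(s,h)$. This contradicts Theorem \ref{hol}.
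\end{proof}

\section{The uniform Tits alternative}\label{tits}

We now come to the main result.

\begin{thm}\label{main}
For all $P$ and $f$ there is an integer $N$ with the following property. Let $G$ have an $f$-proper action with parameters $P$.
\begin{enumerate}
\item Every subgroup of $G$ either contains a non-abelian free group or is finitely generated and virtually abelian.
\item For every finite symmetric set $S\subseteq G$ containing $1$, either $\langle S\rangle$ is virtually abelian or two elements of $S^N$ freely generate a free group.
\end{enumerate}
In particular both conclusions hold, for some $N$, in every coarse median group.
\end{thm}

The finitely generated subgroups which are not virtually abelian therefore have uniform exponential growth and are uniformly non-amenable, with constants independent of the subgroup.

\begin{cor}
In the setting of Theorem \ref{main}(2), suppose that $\langle S\rangle$ is not virtually abelian. Then $|S^{nN}|\geqslant3^n$ for all $n$, and $\max_{s\in S}|s\Phi\setminus\Phi|\geqslant|\Phi|/(2N)$ for every finite $\Phi\subseteq G$.
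\end{cor}

\begin{proof}
Let $a,b\in S^N$ be free generators. The first estimate counts reduced words in them. Since the Cayley graph of a free group is a tree, $|\Phi\cap a\Phi|+|\Phi\cap b\Phi|\leqslant|\Phi|$. So one of $a,b$ moves at least half of $\Phi$ outside $\Phi$, and the second estimate follows.
\end{proof}

In view of Theorem \ref{structure}, it remains to understand sets of finite displacement. From now on the actions in Section \ref{ultra} are assumed to be $f$-proper.

\subsection{Torsion and translation lengths}
\begin{lem}\label{discrete}
There are $\beta,\varepsilon>0$, depending only on $P$ and $f$, such that for any $f$-proper action with parameters $P$, finite subgroups have order at most $\beta$ and elements of infinite order satisfy $\tau\geqslant\varepsilon$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of such actions with either finite subgroups $S_i$ of order tending to infinity, or elements $g_i$ of infinite order with $\tau(g_i)\leqslant1/i$. In the first case let $K$ be trivial. In the second, let $S_i=\{g_i^j:|j|\leqslant i\}$ and let $K\leqslant\Gamma$ be generated by $(g_i^i)$. Elements of $K$ have finite translation length, so they skewer no halfspace. In both cases Lemma \ref{fixed} shows that the ultraproduct of the $S_i$ has finite displacement. This contradicts $f$-properness.
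\end{proof}

\subsection{Counting produces ping-pong}
For spaces of bounded geometry, polynomial growth of intervals is established in \cite{B14,NWZ2}. We need a version without that hypothesis.

\begin{lem}\label{intervals}
There are constants $c,e$, depending only on $P$, such that for $R\geqslant1$ every interval $[a,b]\subseteq X$ with $d(a,b)\leqslant R$ lies in the $c$-neighbourhood of at most $cR^e$ of its points.
\end{lem}

\begin{proof}
We show that there is an $m$ such that, for $T\geqslant m$, any $T$-separated subset of an interval with diameter at most $4T$ has at most $m$ points. Since $[a,b]$ has diameter $O(R)$, the lemma then follows by repeatedly halving the radii in a cover by balls.

If there is no such $m$, a sequence of counterexamples gives an infinite $T$ and infinitely many points in an interval $[a,b]$ of $M$ with pairwise $d_T$-distances in $[1,4]$. By Lemma \ref{measure}, their $\ell_T$-distances lie in some interval $[1,C]$. Take finitely many of these points, and let $\Pi$ be the subalgebra which they generate together with $a,b$. Every halfspace of $\Pi$ separates $a$ from $b$, and those containing $b$ are pairwise nested or transverse. By Dilworth's theorem they split into at most $r$ chains. Weighting them by $\nu_T$, we see that the chosen points embed isometrically in $(\R^r,\ell^1)$. So their number is bounded in terms of $r$ and $C$, a contradiction.
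\end{proof}

\begin{prop}\label{count}
There is an integer $D$, depending only on $P$, with the following property. Let $Y\subseteq\Gamma$ be hyperfinite, let $o\in\X$, and let $1\leqslant R\in\sR$ satisfy $d(o,go)\leqslant R$ for all $g\in Y$. If $|Y|/R^D$ is infinite, then $\langle Y\rangle$ has ping-pong.
\end{prop}

\begin{proof}
Let $n$ be the three-colour Ramsey number $R(r+1,r+1,4)$, and take $D\geqslant2en$. Let $\mathbf x$ be an $n$-tuple of points within distance $R$ of $o$. Build its hull one point at a time, applying Lemma \ref{intervals} in each coordinate. This assigns to $\mathbf x$, coordinatewise, a set $\Omega(\mathbf x)\subseteq\X$ of cardinality at most $CR^{en}$ whose image in $M$ contains $\Hull(\mathbf x)$. Here $C$ depends only on $P$.

Choose an infinite $T$ so small that $nC^2R^Df(2T)<|Y|$. For $g_1,\ldots,g_n\in Y$, let $\mathbf x_j$ consist of $o$ and the points $g_lo$ with $l\neq j$, and let $\mathbf y_j$ consist of $o$ and the points $g_l^{-1}o$ with $l\neq j$. For any $x,y$, at most $f(2T)$ elements $g$ satisfy $d(x,gy)\leqslant T$. So once the other $g_l$ are fixed, there are fewer than $|Y|/n$ choices of $g_j$ with
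\[
d(\Omega(\mathbf x_j),g_j\Omega(\mathbf y_j))\leqslant T.
\]
Counting in each coordinate, we find $g_1,\ldots,g_n$ for which this inequality fails for every $j$. Hence there are halfspaces $h_j$ containing $g_j\Hull(\mathbf y_j)$ and missing $\Hull(\mathbf x_j)$. Put $k_j=g_j^{-1}h_j^*$.

The halfspace $h_j$ contains $g_jo$, and it misses $o$ and the other points $g_lo$. So any two of the $h_j$ are disjoint or transverse. The same holds for the $k_j$, using the points $g_l^{-1}o$. By Ramsey's theorem there are four indices for which the $h_j$ are pairwise disjoint and so are the $k_j$. For distinct $j,l$ among them,
\[
g_jg_l^{-1}h_l^*=g_jk_l\subseteq g_jk_j^*=h_j.
\]
Thus $\langle Y\rangle$ has ping-pong.
\end{proof}

\begin{cor}\label{elliptic}
Let $W\subseteq\Gamma$ be a finite symmetric set containing $1$, with finite displacement. Suppose that, for some infinite $n_0\in\sN$, the hyperfinite set $W^{n_0}$ generates a group without ping-pong. Then $\langle W\rangle$ is virtually abelian of rank at most $D$.
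\end{cor}

\begin{proof}
The maximum of $|W^n|/n^D$ over $1\leqslant n\leqslant n_0$ is attained, so it is finite by Proposition \ref{count}. Hence $\langle W\rangle$ has polynomial growth of degree at most $D$, and it is virtually nilpotent by Gromov's theorem \cite{G}. If $g\in\langle W\rangle$ has infinite order, then by Lemma \ref{discrete} so do almost all of its coordinates, and $\tau(g)\geqslant\varepsilon$. Since $W$ has finite displacement, $\langle g\rangle$ is undistorted in $\langle W\rangle$. A finitely generated virtually nilpotent group with no distorted cyclic subgroup is virtually abelian.
\end{proof}

\subsection{Recognising virtually abelian groups}
The last lemma will allow us to bound the size of $S$.

\begin{lem}\label{local}
Given $\beta$ and $D$, there is an integer $m$ with the following property. Let $V$ be a group whose finite subgroups have order at most $\beta$. Suppose that there is a function $\tau\colon V\to[0,\infty)$ which is a homogeneous seminorm on each abelian subgroup and is bounded away from $0$ on elements of infinite order. Let $Y$ be any generating set of $V$. If every subset of $Y$ with at most $m$ elements generates a virtually abelian group of rank at most $D$, then $V$ is finitely generated and virtually abelian.
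\end{lem}

\begin{proof}
Let $U\leqslant V$ be finitely generated and virtually abelian of rank at most $D$. Write $\FC(U)$ for the subgroup of elements with finite conjugacy class in $U$. Its torsion elements form a finite normal subgroup $\Delta(U)$ with abelian quotient $\FC(U)/\Delta(U)$, and $U/\FC(U)$ is a finite subgroup of $GL_D(\Z)$. By Minkowski's bound on such subgroups, the triple
\[
\big(\operatorname{rank}U,\ [U:\FC(U)],\ |\Delta(U)|\big)
\]
takes boundedly many values. If $U\leqslant U'$ have the same rank, then $\FC(U)=U\cap\FC(U')$ and $\Delta(U)=U\cap\Delta(U')$. So the triple is monotone for the lexicographic order.

Adding two generators at a time, we find $Y_0\subseteq Y$, of size bounded in terms of $\beta$ and $D$, such that $U_0=\langle Y_0\rangle$ has the same triple as $U=\langle Y_0,y,y'\rangle$ for all $y,y'\in Y$. We take $m$ to be this bound plus $2$. For each such $U$ we have $\Delta(U)=\Delta(U_0)=:\Delta$ and $U=U_0\FC(U)$. Thus $\Delta$ is normal in $V$. The groups $\FC(\langle Y_0,y\rangle)$ are normalised by $U_0$, contain $\FC(U_0)$ with finite index, and commute modulo $\Delta$. They generate a subgroup $V_1$ with $V=U_0V_1$. So $V_1$ has finite index, and $V_1/\Delta$ is abelian of torsion-free rank at most $D$.

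The centraliser $V_2$ of $\Delta$ in $V_1$ has finite index and is nilpotent of class at most $2$. The map $x\mapsto x^{2|\Delta|}$ is a homomorphism from $V_2$ onto a central subgroup $\Lambda$. Its kernel and the torsion subgroup of $\Lambda$ are locally finite, hence finite. Now $\tau$ extends to a seminorm on the finite dimensional space $\Lambda\otimes\R$, and the lower bound on $\tau$ shows that the image of $\Lambda$ is discrete. So $\Lambda$ is finitely generated, and hence so is $V$. Finally, a finitely generated finite-by-abelian group is virtually abelian.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\beta,\varepsilon,D,m$ as above.

(1) Apply Section \ref{ultra} to the constant sequence $G\curvearrowright X$. Let $V\leqslant G$ contain no non-abelian free group. By Corollary \ref{free}, its ultrapower has no ping-pong. By Corollary \ref{elliptic}, its finitely generated subgroups are virtually abelian of rank at most $D$. Lemmas \ref{discrete} and \ref{local} now show that $V$ is finitely generated and virtually abelian. We record that its rank is at most $D$.

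(2) Suppose that no $N$ works. Then there are $f$-proper actions $G_i\curvearrowright X_i$ with parameters $P$, and finite symmetric sets $1\in S_i\subseteq G_i$, such that $\langle S_i\rangle$ is not virtually abelian and no two elements of $S_i^i$ freely generate a free group. By Lemma \ref{local} and the rank bound in (1), we may pass to subsets and assume that $|S_i|\leqslant2m+1$. The ultraproduct $S$ of the $S_i$ is then a finite subset of $\Gamma$. Let $L=\langle S\rangle$.

Put $n_0=(\lfloor\sqrt i\rfloor)\in\sN$. Each element of $\langle S^{n_0}\rangle$ has its $i$th coordinate in $S_i^i$ for almost all $i$. By Corollary \ref{free}, this group has no ping-pong. It contains $L$, and it contains $W^{n_0}$ for every finite $W\subseteq L$.

Let $L_0$ be as in Theorem \ref{structure} and let $V=[L_0,L_0]$. Finite subsets of $V$ have finite displacement, so by Corollary \ref{elliptic} they generate virtually abelian groups of rank at most $D$. Finite subgroups of $V$ embed in almost all $G_i$, so they have order at most $\beta$. The ultralimit of $\tau$ is real valued on $V$, is a homogeneous seminorm on abelian subgroups, and is at least $\varepsilon$ on elements of infinite order. By Lemma \ref{local}, $V$ is finitely generated and virtually abelian.

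Since $L_0/V$ is finitely generated and abelian, $L$ is virtually polycyclic, and in particular finitely presented. Its finitely many defining relations hold in almost all coordinates. So for almost all $i$ the group $\langle S_i\rangle$ is a quotient of $L$, and contains no non-abelian free group. By (1) it is virtually abelian, which is a contradiction. \qed

\section{A counterexample for proper actions}\label{example}

Theorem \ref{structure} holds for arbitrary actions, so one may ask whether metric properness would suffice for Theorem \ref{main}. A familiar example shows that it does not.

\begin{prop}
The group $BS(1,2)$ has a metrically proper isometric action on a geodesic coarse median space of rank at most $2$, coarsely preserving the median. It is not virtually abelian and contains no non-abelian free group.
\end{prop}

\begin{proof}
Realise $BS(1,2)$ as the group of maps $z\mapsto2^nz+q$ with $n\in\Z$ and $q\in\Z[1/2]$. It is metabelian and not virtually abelian. It acts on the upper half plane and on its Bass--Serre tree. Both spaces are hyperbolic, so they have coarse medians of rank $1$ which all isometries preserve up to a uniform error \cite{B13}. The $\ell^1$-product carries the product coarse median. A bound on the displacement of a base point in the half plane bounds $|n|$ and $|q|$, and a bound in the tree then bounds the denominator of $q$. So the diagonal action is metrically proper.
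\end{proof}

\end{document}
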